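\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist[enumerate]{label=(\roman*),topsep=0.5ex,itemsep=0.3ex}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
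\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Gtil}{\widetilde{G}}
\newcommand{\Mtil}{\widetilde{\mathcal{M}}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf A normal subgroup theorem for II$_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove a von Neumann algebra version of Margulis' normal subgroup theorem for irreducible lattices $\Gamma$ in products of rank one groups, including $\PSL_2(\Z[1/p])$, the Hilbert modular groups and the simple groups of Burger and Mozes: every regular von Neumann subalgebra of a cocycle twisted group factor $L_\mu(\Gamma)$ is finite dimensional or has finite index. Twisting a suitable simple lattice by a generic $2$-cocycle, we obtain II$_1$ factors that are simple in the following sense: every regular subalgebra is finite dimensional, or is the relative commutant of a finite dimensional subalgebra.
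\end{abstract}

\section{Introduction and main results}

A von Neumann subalgebra $P$ of a II$_1$ factor $M$ is \emph{regular} if the unitaries that normalize $P$ generate $M$. Regular subalgebras play the role of normal subgroups. They record the classical ways of building $M$ from smaller pieces: a tensor product decomposition, a Cartan subalgebra, a twisted groupoid decomposition and a cocycle crossed product decomposition all come with a regular subalgebra.

Many indecomposability theorems exclude regular subalgebras of one specific kind. The free group factors have no Cartan subalgebra \cite{Voi96} and are prime \cite{Ge98}. The factors of icc hyperbolic groups have no diffuse amenable regular subalgebra \cite{OP10,CS13}. Primeness was proven in \cite{DHI19} for irreducible lattices in products of rank one Lie groups. Extending a result of \cite{Ioa11}, Donvil and Vaes found in \cite[Theorem B]{DV25} II$_1$ factors that are not virtually isomorphic to any twisted groupoid von Neumann algebra. Very recently, II$_1$ factors without nontrivial crossed product decompositions were constructed in \cite{FIT26}.

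Behind these results lies a basic question: is there a II$_1$ factor with no diffuse regular subalgebra of infinite index at all? To our knowledge, no example was known. By the normal subgroup theorem of Margulis \cite{Mar91}, the natural candidates are the factors $L(\Gamma)$ of irreducible higher rank lattices. For such factors, there are rigidity theorems for subalgebras that are normalized by $\Gamma$ itself \cite{AB21,KP23}. For property (T) lattices in characteristic zero, the bifinite bimodules with other twisted icc group factors are classified in \cite{OAI26}. But the normalizer of a general regular subalgebra $P$ has no a priori relation to $\Gamma$, and $P$ need not be a group algebra.

We prove the normal subgroup theorem for $L(\Gamma)$ when all simple factors of the ambient group have rank one. By a \emph{rank one group}, we mean
\begin{itemize}[topsep=0.5ex,itemsep=0.3ex]
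\item a connected simple Lie group of real rank one with trivial center, or
\item a closed, noncompact, topologically simple subgroup of $\Aut T$ that acts transitively on $\partial T$, where $T$ is a locally finite tree with all degrees at least $3$.
\end{itemize}
The second family contains the groups $\mathbf{G}(K)^+$, with $\mathbf{G}$ an adjoint simple algebraic group of rank one over a $p$-adic field $K$. We call these groups and the Lie groups \emph{classical}.

Let $G = G_1 \times \cdots \times G_n$ be a product of $n \geq 2$ rank one groups. A lattice $\Gamma < G$ is \emph{irreducible} if it projects densely to every proper subproduct. We denote by $\cL$ the class of irreducible lattices such that $\Gamma < G$ is cocompact or all $G_k$ are classical. This class contains the groups $\PSL_2(\Z[1/p])$ and $\PSL_2(\Z[\sqrt{2}])$, property (T) lattices in products of copies of $\operatorname{PSp}(m,1)$, and the simple groups of \cite{BM00b}.

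We say that $P \subset M$ has finite index if $L^2(M)$ is finitely generated as a $P$-module.

\begin{letterthm}\label{thm.A}
Let $\Gamma$ be a lattice in $\cL$, let $\mu \in Z^2(\Gamma,\T)$ be any $2$-cocycle and $t > 0$. Every regular von Neumann subalgebra of $L_\mu(\Gamma)^t$ is finite dimensional or has finite index.
\end{letterthm}

In particular, $L_\mu(\Gamma)^t$ is never the cocycle crossed product of an infinite dimensional von Neumann algebra by an infinite group. Regularity cannot be weakened to quasi-regularity, as the subfactor $L(\PSL_2(\Z)) \subset L(\PSL_2(\Z[1/p]))$ shows.

Every II$_1$ factor $M = M_d(\C) \ot M^{1/d}$ has some obvious regular subalgebras, namely $M_d(\C)$, its diagonal, and their relative commutants. Our second result gives factors in which all regular subalgebras come from finite dimensional ones in this way. They are the analogues of infinite simple groups.

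\begin{letterthm}\label{thm.B}
There exist a lattice $\Gamma \in \cL$ and a $2$-cocycle $\mu \in Z^2(\Gamma,\T)$ such that for all $t > 0$, every regular von Neumann subalgebra of $L_\mu(\Gamma)^t$ is either finite dimensional, or the relative commutant of a finite dimensional subalgebra. In particular, $L_\mu(\Gamma)^t$ has no proper irreducible regular subfactor.
\end{letterthm}

We use the group theoretic normal subgroup theorem and do not reprove it. Our method does not apply to lattices in simple groups of higher rank.

The proof of Theorem \ref{thm.A} goes as follows. Write $M = L_\mu(\Gamma)$. In Section \ref{sec.regular}, we use the dichotomy theorem of \cite{BDV18}, a locally compact version of \cite{PV14}, to reduce to an irreducible regular subfactor $P$. Then $M$ is a cocycle crossed product of $P$ by an unknown group $\Lambda$. As in \cite{Ioa11,DV25}, we study the comultiplication $\Theta : M \to L(\Lambda) \ovt M$. Here $L(\Lambda)$ need not embed into $M$, so nothing is known about the first tensor factor.

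We treat that factor as an arbitrary coefficient algebra and view $\Theta$ as a von Neumann coupling \cite{IPR24} of $\Gamma$ with itself. After inducing to $G$, we prove in Theorem \ref{thm.taut} that this noncommutative coupling contains an equivariant copy of $L^\infty(G)$. This is the central step. It is an analogue of the rigidity theorem of Monod and Shalom \cite{MS04} for irreducible actions of product groups. The passage from $\Gamma$ to commuting subgroups of $G$ is inspired by \cite{DHI19}.

As in Furman's work \cite{Fur99}, we then obtain a $\Gamma$-invariant probability measure on $\Aut(G)/\Gamma$. Coassociativity of $\Theta$ makes this measure idempotent, and diffuseness of $P$ then forces it to be atomic. An atom gives a homomorphism from $\Gamma$ to a locally compact group with an invariant neighborhood of the identity, to which we apply the classical normal subgroup theorem. To prove Theorem \ref{thm.B}, we take $\Gamma$ simple and use $\mu$ to destroy the finitely many remaining symmetries.

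\section{Preliminaries}

Throughout, we fix a lattice $\Gamma < G = G_1 \times \cdots \times G_n$ in $\cL$ and $\mu \in Z^2(\Gamma,\T)$. We write $M = L_\mu(\Gamma)$, with canonical unitaries $(u_\ga)_{\ga \in \Gamma}$. On $L^2(M) = \ell^2(\Gamma)$, we denote by $\rho_\ga$ the right multiplication by $u_\ga^*$ and by $p_\ga$ the projection onto $\C u_\ga$.

For $J \subset \{1,\ldots,n\}$, we write $G_J = \prod_{k \in J} G_k$, with projection $\pr_J : G \to G_J$. We write $G_{\hat{k}}$ for the product of all factors except $G_k$. All these groups are unimodular, and their closed normal subgroups are the subproducts.

\subsection{The lattices}

We use the following two theorems.

\emph{The normal subgroup theorem} \cite{Mar91,BM00b,BS06}. Every nontrivial normal subgroup of $\Gamma$ has finite index.

\emph{The Howe--Moore theorem} \cite{HM79,BM00b,Cio15}. If a unitary representation of $G_J$ has no nonzero $G_k$-invariant vector for any $k \in J$, its coefficients belong to $C_0(G_J)$.

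Let $X_k$ be the symmetric space or tree of $G_k$, scaled so that isomorphic groups have isometric spaces. We denote by $\Gtil$ the normalizer of $G$ in the isometry group of $X_1 \times \cdots \times X_n$. This is a locally compact second countable group.

\begin{lemma}\label{lem.groups}
The following statements hold.
\begin{enumerate}
\item No nontrivial element of $G_k$ has an open centralizer, and $\pr_k$ is injective on $\Gamma$.
\item Every topological automorphism of $G$ equals $\Ad g$ for some $g \in \Gtil$.
\item The only probability measure on $\Gtil$ that is invariant under conjugation by $\Gamma$ is $\delta_e$.
\item A closed subgroup $H < \Gtil$ that contains $\Gamma$ is countable or contains $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first claim is clear for Lie groups. In the tree case, the elements with an open centralizer form a normal subgroup. If it is nontrivial, it is dense, so that $G_k$ is generated by a compact open subgroup $U$ and finitely many such elements. An open normal subgroup of $U$ that commutes with these elements is then normal in $G_k$. This is impossible, as $G_k$ is topologically simple, noncompact and nondiscrete. Next, $\Gamma \cap G_{\hat{k}}$ is discrete and, by irreducibility, normal in $G_{\hat{k}}$. So it is trivial.

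(ii) An automorphism permutes the $G_k$, and $X_k$ is the set of maximal compact subgroups of $G_k$. In the tree case, the local actions are $2$-transitive \cite[Lemma 3.1.1]{BM00a}. So two vertices are adjacent iff the intersection of their stabilizers lies in exactly two maximal compact subgroups.

(iii) Averaging over $G/\Gamma$, we may assume that the measure is $G$-invariant. Let $a \in G_k$ be hyperbolic. By Poincar\'e recurrence, for a.e.\ $g$, the sequence $a^{-m} g a^m$ has a bounded subsequence, so that $g$ fixes the attracting point of $a$ in $\partial X_k$. Countably many such points are dense in $\partial X_k$. So a.e.\ $g$ acts trivially on every $\partial X_k$ and equals $e$.

(iv) Put $H_0 = H \cap G$. By (iii), conjugation embeds $H$ into the set of homomorphisms $\Gamma \to H_0$. Since $\Gamma$ is finitely generated, $H$ is countable if $H_0$ is discrete. Assume that $H_0$ is not discrete. It suffices to find $k$ with $H_0 \cap G_k \neq \{e\}$. Indeed, this group is normalized by $\pr_k(\Gamma)$, so it equals $G_k$, and $\Gamma G_k$ is dense in $G$.

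If all $G_k$ are classical, $H_0$ meets the product of the real factors, or the product of the $p$-adic factors for some $p$, in a Lie subgroup of positive dimension. Its Lie algebra is $\Ad \Gamma$-invariant, hence an ideal by Borel density, and we are done.

If $\Gamma$ is cocompact, take $h_m \to e$ in $H_0$ and $k$ with $\pr_k(h_m) \neq e$ for all $m$. Let $S$ be a compact symmetric generating neighborhood of $e$ in $G_k$. By the argument in (iii), nontrivial conjugacy classes of $G_k$ are unbounded. So for large $m$, we find $g_m \in G_k$ with $g_m \pr_k(h_m) g_m^{-1} \in S^3 \setminus S$. Write $g_m = c_m \ga_m$ with $c_m$ bounded in $G$ and $\ga_m \in \Gamma$. Any limit point of $\ga_m h_m \ga_m^{-1}$ is a nontrivial element of $H_0 \cap G_k$.
\end{proof}

\subsection{Tightness and amenability in the direction of a factor}

Let $\cQ = \cQ_0 \rtimes_\mu \Gamma$ be the twisted crossed product for a trace preserving action on a semifinite von Neumann algebra $(\cQ_0,\Tr)$. Tensor products $\cQ_0 \ovt M$ are a special case. For $J \subset \{1,\ldots,n\}$, we put $\cQ_J = (\cQ_0 \ovt L^\infty(G_J)) \rtimes_\mu \Gamma$, where $\Gamma$ acts on $G_J$ by left translation. Right translation gives a trace preserving action $\al$ of $G_J$ on $\cQ_J$ with fixed point algebra $\cQ$. For $x = \sum_\ga x_\ga u_\ga$ in $L^2(\cQ)$ and Borel sets $C,D \subset G_J$, we have
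\begin{equation}\label{eq.corner}
\|1_C \, x \, 1_D\|_2^2 = \sum_{\ga \in \Gamma} \|x_\ga\|_2^2 \; \operatorname{Haar}(C \cap \ga D) \; .
\end{equation}

Fix a projection $f \in \cQ$ of finite trace. A bounded subset of $f \cQ f$ is \emph{$J$-tight} if $\sum_{\pr_J(\ga) \notin C} \|x_\ga\|_2^2 \to 0$ uniformly on this set, as the compact set $C$ increases to $G_J$. A subalgebra is $J$-tight if its unit ball is. This is equivalent to being $k$-tight for all $k \in J$. A bounded sequence $w_m \in f \cQ f$ is \emph{$J$-escaping} if $\|1_C w_m 1_C\|_2 \to 0$ for every compact $C \subset G_J$. A subalgebra is $J$-escaping if it contains a $J$-escaping sequence of unitaries.

\begin{lemma}\label{lem.tight}
The following statements hold.
\begin{enumerate}
\item If $w_m \in \cU(f\cQ f)$ is $J$-escaping, then $\Ad w_m \to 0$ weakly on $L^2(f \cQ_J f)$, and $a w_m b$ is $J$-escaping for all $a,b \in f \cQ f$.
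\item If a subgroup $\cG < \cU(f \cQ f)$ contains no $J$-escaping sequence, there is a compact $C \subset G_J$ such that the $\|\cdot\|_2$-closed convex hull of $\{w 1_C w^* \mid w \in \cG\}$ contains a nonzero element commuting with $\cG$.
\item For every von Neumann subalgebra $B \subset f \cQ f$, there is a projection $z$ in the center of $\cN_{f\cQ f}(B)''$ such that $Bz$ is $J$-tight and $B(f-z)$ is $J$-escaping.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (i) follows because $1_C \to 1$ strongly. In (ii), there are $C$ and $\varepsilon > 0$ with $\Tr(w 1_C w^* 1_C) \geq \varepsilon$ for all $w \in \cG$. We take the element of minimal norm in the closed convex hull.

For (iii), let $z$ be the supremum of the finite trace projections $q \in B' \cap f \cQ_J f$. It is invariant under $\al$ and under the normalizer of $B$, so it lies in the stated center. For such $q$ and $b$ in the unit ball of $B$, we have $\|(1-1_C) b q\|_2 \leq \|(1-1_C) q\|_2$. Hence $\|(1-1_C) b \xi\|_2 \to 0$ uniformly in $b$, for every $\xi \in z L^2(\cQ_J)$. Taking $\xi = z 1_D$ and using \eqref{eq.corner}, we find that $Bz$ is $J$-tight. By (ii), $B(f-z)$ is $J$-escaping.
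\end{proof}

Define the coaction $\Phi_k : \cQ \to \cQ \ovt L(G_k)$ by $\Phi_k(x u_\ga) = x u_\ga \ot \lambda_{\pr_k(\ga)}$ for $x \in \cQ_0$. We say that $B \subset f \cQ f$ is \emph{$k$-amenable} if there is a $\Phi_k(B)$-central positive functional $\Om$ on
\begin{equation}\label{eq.big}
\Phi_k(f) \, \bigl(\cQ \ovt B(L^2(G_k))\bigr) \, \Phi_k(f)
\end{equation}
such that $\Om \circ \Phi_k = \Tr$ on $f \cQ f$. Abelian subalgebras are $k$-amenable. No amplification of $M$ is $k$-amenable in itself. Otherwise, we would get a $\Gamma$-invariant mean on $L^\infty(G_k)$, and $G_k$ would be amenable by density of $\pr_k(\Gamma)$.

\begin{theorem}[\cite{BDV18}]\label{thm.BDV}
Let $B \subset f \cQ f$ be a $k$-escaping von Neumann subalgebra.
\begin{enumerate}
\item If $B$ is $k$-amenable, then $\cN_{f \cQ f}(B)''$ is $k$-amenable.
\item The relative commutant $B' \cap f \cQ f$ is $k$-amenable.
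\end{enumerate}
\end{theorem}
\begin{proof}
The group $G_k$ is weakly amenable and has property (S), see \cite[Examples D]{BDV18}. By Lemma \ref{lem.tight}(i), $L^2(f \cQ_k f)$ has no nonzero $B$-central vector. In the terminology of \cite{BDV18}, this says that $B$ cannot be $\Phi_k$-embedded. So (i) is \cite[Theorem F]{BDV18}.

To deduce (ii), take the tensor product of $\cQ_0$ with infinitely many copies of $M_2(\C)$. Let $\si_m$ be the flip matrix in the $m$'th copy. Given $b_m \in \cU(B)$, put $D_m = \operatorname{diag}(b_m,f)$ in that copy and
$$s_m = D_1 \cdots D_m \, \si_m \, D_m^* \cdots D_1^* \; .$$
The $s_m$ are commuting self-adjoint unitaries, and they commute with $B' \cap f \cQ f$. By Lemma \ref{lem.tight}(i), we can choose the $b_m$ inductively so that $(s_m)$ is $k$-escaping. Now apply (i) to the abelian algebra generated by the $s_m$.
\end{proof}

We write $\cN_J = L^\infty(G_J) \rtimes_\mu \Gamma$. By the commutation theorem for crossed products,
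\begin{equation}\label{eq.functions}
\cN_J = \bigl\{ x \in L^\infty(G_J, B(\ell^2(\Gamma))) \bigm| x(\ga g) = \rho_\ga \, x(g) \, \rho_\ga^* \;\;\text{for all}\;\; \ga \in \Gamma \bigr\} \; .
\end{equation}
In this picture, $M$ consists of the constant functions and $\al_t(x)(g) = x(gt)$. The representation $\al$ on $L^2(\cN_J)$ is a multiple of the regular representation.

\subsection{Continuous vectors}

Let $J$ be a proper nonempty subset of $\{1,\ldots,n\}$ and $\pi$ a unitary representation of $\Gamma$. As in \cite{Sha00}, a vector $\xi$ is \emph{$J$-continuous} if $\pi(\ga_m) \xi \to \xi$ whenever $\pr_J(\ga_m) \to e$. These vectors form a closed invariant subspace on which $\pi$ extends continuously to $G_J$.

A $G_{\hat{k}}$-invariant vector of $\Ind_\Gamma^G \pi$ is a $\Gamma$-equivariant function on $G_k$. Its convolutions with elements of $C_c(G_k)$ are continuous and take $k$-continuous values. So we get the following.
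\begin{equation}\label{eq.induced}
\parbox{0.82\textwidth}{If all $k$-continuous vectors of $\pi$ are $\Gamma$-invariant, then all $G_{\hat{k}}$-invariant vectors of $\Ind_\Gamma^G \pi$ are constant functions.}
\end{equation}

Every $M$-$M$-bimodule carries the representation $\xi \mapsto u_\ga \xi u_\ga^*$ of $\Gamma$. Conversely, a representation $\pi$ on $\cK$ defines the bimodule $H_\pi = \cK \ot L^2(M)$, with $u_\ga \cdot (\xi \ot x) \cdot y = \pi(\ga)\xi \ot u_\ga x y$.

\begin{lemma}\label{lem.continuous}
Let $J$ be a proper nonempty subset of $\{1,\ldots,n\}$.
\begin{enumerate}
\item We have $M' \cap \cN_J = \C 1$. In particular, $M$ is a factor.
\item In any $M$-$M$-bimodule, a subrepresentation $\pi$ consisting of $J$-continuous vectors generates a subbimodule isomorphic to $H_\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\ga \neq e$. By Lemma \ref{lem.groups}(i), there are $a_m \in \Gamma$ with $\pr_J(a_m) \to e$ such that the elements $a_m \ga a_m^{-1}$ are distinct.

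(i) If $x \in \cN_J$ commutes with $M$, then $|x_{a_m \ga a_m^{-1}}| = a_m \cdot |x_\ga| \to |x_\ga|$ locally in $L^2$, while $\sum_m |x_{a_m \ga a_m^{-1}}|^2$ is bounded. So $x_\ga = 0$. The remaining coefficient $x_e$ is $\Gamma$-invariant, hence constant.

(ii) For $J$-continuous vectors $\xi,\eta$, we have $|\langle \xi u_\ga,\eta\rangle| = \lim_m |\langle \xi u_{a_m \ga a_m^{-1}},\eta\rangle| = 0$.
\end{proof}

\begin{lemma}\label{lem.mixing}
Let $J \subset \{1,\ldots,n\}$ and let $P \subset M$ be $J$-escaping. Let $\pi$ be a nonzero representation of $\Gamma$ whose coefficients tend to zero as $\pr_J(\ga) \to \infty$. Then $H_\pi$ is not contained in any $M$-$M$-bimodule that is generated by $P$-central vectors.
\end{lemma}
\begin{proof}
Otherwise, $H_\pi$ has a nonzero $P$-central vector. But for a $J$-escaping sequence $w_m \in \cU(P)$ and $a,b \in M$,
$$|\langle w_m (\xi \ot a) w_m^*, \eta \ot b\rangle|^2 \leq \|a\|^2 \, \|b\|^2 \sum_\ga |\langle \pi(\ga)\xi,\eta\rangle|^2 \, |(w_m)_\ga|^2 \to 0 \; .$$
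So $\Ad w_m \to 0$ weakly on $H_\pi$, a contradiction.
\end{proof}

\section{Regular subalgebras are nonamenable in every direction}\label{sec.regular}

The following result fails for reducible lattices.

\begin{proposition}\label{prop.regular}
Let $P \subset M^t$ be a diffuse regular von Neumann subalgebra. Then $P' \cap M^t$ is finite dimensional and, for every $k$, the algebra $P$ is $k$-escaping and not $k$-amenable.
\end{proposition}
\begin{proof}
Write $M^t = p(M_d(\C) \ot M)p$ and $\cH = p(\C^d \ot \ell^2(\Gamma))$. Let $\cG$ be the normalizer of $P$ and let $J$ be the set of $k$ for which $P$ is $k$-tight. By Lemma \ref{lem.tight}(iii), $P$ is $k$-escaping for all $k \notin J$. Since $\Gamma < G$ is discrete and the unit ball of $P$ is not $\|\cdot\|_2$-compact, $J \neq \{1,\ldots,n\}$.

{\bf Step 1.} For $k \notin J$, there is no nonzero $\Phi_k(P)$-central positive functional $\Om$ on the algebra \eqref{eq.big}, taken for $\cQ = M_d(\C) \ot M$ and $f = p$, such that $\Om \circ \Phi_k$ is normal.

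Indeed, the densities of the functionals $\Om \circ \Phi_k$ form a closed convex cone in $L^1(M^t)$ that is invariant under $\Ad \cG$. If this cone is nonzero, it contains $p$, because $\cG' \cap M^t = \C p$. Then $P$ is $k$-amenable. By Theorem \ref{thm.BDV}(i), so is $M^t$, which is absurd.

{\bf Step 2.} Put $\cN = p(M_d(\C) \ot \cN_J)p$ and $\cC = P' \cap \cN$. The algebra $\cC$ is globally invariant under the commuting actions $\al$ and $\Ad \cG$. By Lemma \ref{lem.tight}(ii), it contains a nonzero projection $f$ of finite trace. We claim that $f \cC f$ is $k$-tight for all $k$, where we now take $\cQ = M_d(\C) \ot \cN_J$.

For $k \in J$, this holds because $\|x - 1_C x 1_C\|_2 \leq 2 \|(1-1_C)f\|_2$ on the unit ball of $f \cN f$. Let $k \notin J$. If the claim fails, Lemma \ref{lem.tight}(iii) gives a nonzero projection $f_0 \leq f$ commuting with $P$ and $f \cC f$, such that $(f \cC f) f_0$ is $k$-escaping. By Theorem \ref{thm.BDV}(ii), $P f_0$ is $k$-amenable. Composing the resulting functional with the compression by $\Phi_k(f_0)$, we contradict step~1.

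If $J = \emptyset$, we can take $f = p$. Then the unit ball of $P' \cap M^t$ is $\|\cdot\|_2$-compact, so that this algebra is atomic. It is finite dimensional because $\cG$ acts ergodically on it. So it remains to assume that $J \neq \emptyset$ and to reach a contradiction.

{\bf Step 3.} We show that $\cC$ is of type I and that $\al$ acts essentially freely on its center.

By \eqref{eq.functions}, we have $\cN \subset L^\infty(G_J) \ovt B(\cH)$, which is a corner of the basic construction over $L^\infty(G_J)$. By step~2, there is a finite set $S \subset \Gamma$ such that $\sum_{\ga \in S} \|w_\ga\|_2^2 \geq \Tr(f)/2$ for all $w \in \cU(f \cC f)$. As in \cite[Theorem 2.1]{Pop06}, the element of minimal $\|\cdot\|_2$ in the closed convex hull of the $w p_e w^*$ is thus nonzero. One of its spectral projections is a nonzero projection $T \leq f$ in $L^\infty(G_J) \ovt B(\cH)$ that commutes with $f \cC f$ and such that $T(g)$ has finite rank for a.e.\ $g$. So $\cC$ has a type I direct summand. By Lemma \ref{lem.continuous}(i), $\cG$ acts ergodically on $\cC$. Hence $\cC$ is of type I.

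Write $\cZ(\cC) = L^\infty(Y)$, where $C(Y)$ is a separable, weakly dense, $\al$-invariant unital C$^*$-subalgebra on which $\al$ is norm continuous. The stabilizer map $y \mapsto \operatorname{Stab}_{G_J}(y)$ is invariant under the ergodic action of $\cG$. So it is a.e.\ equal to a closed normal subgroup $L < G_J$.

Assume that $L \neq \{e\}$. Since $\cC$ is of type I, we can write $\al_l|_\cC = \Ad U_l$ for $l \in L$, with $U_l \in \cU(\cC)$. The action of $\cG$ multiplies $U_l$ by central unitaries. So it fixes the commutators $U_l U_{l'} U_l^* U_{l'}^*$, which are thus scalar. Since $[L,L]$ is dense in $L$, the noncompact group $L$ fixes $f \in L^2(\cN)$. This is absurd, so that $L = \{e\}$.

{\bf Step 4.} Every $x \in C(Y)$ is a continuous function $G_J \to B(\cH)$. Evaluation at $e$ defines a representation $\varphi : C(Y) \to B(\cH)$ that commutes with $P$ and satisfies
$$x(g) = \varphi(\al_g(x)) \quad\text{and}\quad \rho_\ga \, \varphi(x) \, \rho_\ga^* = \varphi(\al_\ga(x)) \; .$$
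Since $T$ commutes with $\cZ(\cC)$, the algebra $\varphi(C(Y))$ commutes with a nonzero finite rank projection $T(g)$. So for some $y \in Y$, the joint eigenspace $\cH_y \subset \cH$ of $\varphi$ is nonzero.

Take a unit vector $\xi \in \cH_y$ and a probability density $\eta$ on $G_J$. The normal state $x \mapsto \int \langle x(g)\xi,\xi\rangle \, \eta(g) \, dg$ on $\cZ(\cC)$ is carried by the orbit $G_J \cdot y$. This orbit thus has positive measure, and $y$ has trivial stabilizer by step~3. Therefore the subspaces $\rho_\ga \cH_y = \cH_{\ga \cdot y}$, $\ga \in \Gamma$, are orthogonal, so that $\dim \cH_y \leq \dim_M \cH < \infty$. But $\cH_y$ is invariant under the diffuse algebra $P$. This is a contradiction.
\end{proof}

\section{Commuting ergodic actions}

For finite groups, a noncommutative bi-Galois object comes from an abelian normal subgroup, see \cite{Dav01,EG01,IK02}. We adapt the $R$-matrix argument of \cite{EG01} to our setting.

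\begin{proposition}\label{prop.torsor}
Let $L$ be a rank one group and $\al$ a continuous ergodic action of $L$ on a von Neumann algebra $\cB$ with separable predual. Assume that $\int_L \al_l(x^*x) \, dl$ is bounded for some nonzero $x \in \cB$, and that $\al$ commutes with an ergodic action $\be$ of some group. Then $\al$ is conjugate to the translation action on $L^\infty(L)$.
\end{proposition}
\begin{proof}
The action $\al$ is nontrivial, hence faithful. Let $\varrho = \lambda \ot 1$ on $\cK_1 = L^2(L) \ot \ell^2$, and let $\cK_0 = \ell^2$. Denote by $\cF$ the fixed point algebra of $\Ad(1 \oplus \varrho) \ot \al$ on $B(\cK_0 \oplus \cK_1) \ovt \cB$, and by $q_0, q_1 \in \cF$ the projections onto the two summands. For $y \in \cB$, the function $\widehat{y} : l \mapsto \al_l(y)$ defines an element of $q_1 \cF q_1$.

We first show that $\cF$ is a factor. We have $q_0 \cF q_0 = B(\cK_0) \ot 1$. Viewing $\widehat{x}$ as a column in $B(\C,L^2(L)) \ovt \cB$, we see that $q_1 \cF q_0 \neq \{0\}$. The central support $z$ of $q_0$ in $\cF$ is $(\id \ot \be)$-invariant. So $z q_1 = z_1 \ot 1 \ot 1$ for a nonzero projection $z_1 \in \lambda(L)'$. This projection commutes with the slices of all $\widehat{y}$. These slices generate $L^\infty(L)$, because $\al$ is faithful. So $z_1 = 1$ and $\cF$ is a type I factor. In particular, $q_0 \sim q_1$.

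Given a representation $\pi$ of $L$ on $\cK$, we call \emph{$\pi$-frame} any unitary $U \in B(\cK,\cK') \ovt \cB$ satisfying $(\id \ot \al_l)(U) = U(\pi(l) \ot 1)$, where $\cK'$ is an arbitrary Hilbert space. We just proved that a $\varrho$-frame exists. If $U$ is a $\pi$-frame, $U'$ is a $\pi'$-frame and $T$ intertwines $\pi$ and $\pi'$, then $U'(T \ot 1)U^*$ is $\al$-invariant. So,
\begin{equation}\label{eq.natural}
U' (T \ot 1) = (S \ot 1) U \quad\text{for some operator $S$.}
\end{equation}
In particular, $\be$ multiplies a frame on the left by unitaries of the form $S \ot 1$. Thus $(U'_{23} U_{13})^* U_{13} U'_{23}$ is $\be$-invariant, and we can define a unitary $c(U,U')$ by
$$U_{13} \, U'_{23} = U'_{23} \, U_{13} \, (c(U,U') \ot 1) \; .$$
It commutes with $\pi \ot \pi'$. By \eqref{eq.natural}, it is natural in both variables with respect to intertwiners.

Fix a $\varrho$-frame $U$ and put $c = c(U,U)$. By naturality, $c \in \varrho(L)'' \ovt \varrho(L)''$. Let $\Delta$ be the comultiplication of the group von Neumann algebra $\varrho(L)''$. The product $U_{13}U_{23}$ is a frame for $\varrho \ot \varrho \cong \varrho$. Using naturality, and then moving one copy of $U$ past two others, we get
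$$(\id \ot \Delta)(c) = c(U,U_{13}U_{23}) = c_{13} \, c_{12} \; .$$
Since $\Delta$ is cocommutative, $c_{12}$ and $c_{13}$ commute. So the first leg of $c$ generates an abelian von Neumann algebra $\cA$. Since $c_{21} = c^*$, we have $c \in \cA \ovt \cA$. Since $c$ commutes with $\varrho \ot \varrho$, the algebra $\cA$ is normalized by $\varrho(L)$. Hence $\{l \in L \mid \varrho(l) \in \cA\}$ is an abelian normal subgroup of $L$, and thus trivial.

Disintegrating over the first leg, we view $c$ as a measurable family of unitaries $v \in \cA$ with $\Delta(v) = v \ot v$. Such unitaries belong to $\varrho(L)$ by \cite{Eym64}. We conclude that $c = 1$.

So the coefficients of $U$ generate an abelian von Neumann algebra. For every $y \in \cB$, we have $U \widehat{y} U^* \in B(\cK_0) \ot 1$, so that this abelian algebra equals $\cB$. An ergodic integrable action on an abelian algebra is of the form $L^\infty(L/K)$ with $K$ compact. The stabilizer map is $\be$-invariant, so that $K$ is normal and hence trivial.
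\end{proof}

\section{Rigidity for embeddings with arbitrary coefficients}

Let $(R,\tau)$ be a tracial von Neumann algebra with separable predual and $\Theta : M \to R \ovt M$ a unital normal $*$-homomorphism. We write $\cM = R \ovt B(\ell^2(\Gamma))$, with its natural trace $\Tr$. The following terminology is borrowed from \cite{BFS13}.

\begin{definition}
We call $\Theta$ \emph{taut} if there is a projection valued measure $E$ on $\Gtil$, with values in $\cM$ and $E(\Gtil) = 1$, such that for all $\ga \in \Gamma$ and all Borel sets $C$,
$$\Theta(u_\ga) \, E(C) \, \Theta(u_\ga)^* = E(\ga C) \quad\text{and}\quad \rho_\ga \, E(C) \, \rho_\ga^* = E(C \ga^{-1}) \; .$$
When $C$ is right $\Gamma$-invariant, $E(C) \in R \ovt M$. So $\nu_\Theta = \tau \circ E$ is a $\Gamma$-invariant probability measure on $\Gtil/\Gamma$.
\end{definition}

\subsection{Irreducible embeddings are taut}

\begin{theorem}\label{thm.taut}
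Assume that $\Theta(x) = V(1 \ot x)V^*$ for a unitary $V \in \cM$, so that $\Theta(M)' \cap \cM$ is tracial. Assume that the following holds for every $k$.
\begin{enumerate}
\item $\Theta(M) \subset R \ovt M$ is not $k$-amenable.
\item For the representation $\Ad \Theta(u_\ga)$ on $L^2(R \ovt M)$ and for the representation $\Ad \rho_\ga$ on $L^2(\Theta(M)' \cap \cM)$, the only $k$-continuous vectors are the scalars.
\end{enumerate}
Then $\Theta$ is taut.
\end{theorem}
\begin{proof}
Given an action of $\Gamma$ on a von Neumann algebra $\cA$, we denote by $\Ind \cA$ the algebra of bounded measurable functions $F : G \to \cA$ with $F(\ga g) = \ga \cdot F(g)$. The group $G$ acts on it by right translation.

Let $\Gamma \times \Gamma$ act on $\cM$ by $\Ad(\Theta(u_\ga)\rho_{\ga'})$, and let $\Mtil$ be the induced algebra of functions on $G \times G$. Denote by $\be$ and $\al$ the actions of the first and the second copy of $G$. They preserve the induced trace. With the right normalization, this trace is given by
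\begin{equation}\label{eq.trace}
\Tr(x) = \tau\Bigl(\int_G \al_g(x) \, dg\Bigr) \quad\text{for}\;\; x \geq 0 \; ,
\end{equation}
where $\tau$ is the tracial state on $\Mtil^\al = \Ind(R \ovt M)$. Because of the unitary $V$, the representation $\be$ on $L^2(\Mtil)$ is a multiple of the regular representation. By (ii) and \eqref{eq.induced},
\begin{equation}\label{eq.ergodic}
\be(G_{\hat{k}}) \times \al(G) \quad\text{and}\quad \be(G) \times \al(G_{\hat{k}}) \quad\text{act ergodically on $\Mtil$, for every $k$.}
\end{equation}

{\bf Step 1.} Fix $i$. By \eqref{eq.functions}, the fixed point algebra of $\al(G_{\hat{i}})$ equals $\cA_i = \Ind(R \ovt \cN_i)$, which has its own invariant semifinite trace. We prove that for some $j = j(i)$, the group $\be(G_{\hat{j}})$ fixes a nonzero finite trace projection in $\cA_i$.

Let $z_k$ be the supremum of the finite trace projections in $\cA_i$ that are fixed by $\be(G_k)$. By \eqref{eq.ergodic}, $z_k \in \{0,1\}$. If $z_k = 1$, there is a faithful trace preserving conditional expectation onto the fixed points of $\be(G_k)$, and it commutes with $\be(G)$. Composing such expectations, we see that it suffices to prove that $z_k = 0$ for at most one $k$.

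Choose countable dense subgroups $\Sigma_k < G_k$ and put $\Sigma = \Sigma_1 \times \cdots \times \Sigma_n$. A fundamental domain identifies $\Ind \cA$ with $L^\infty(G/\Gamma) \ovt \cA$, where the action is given by a cocycle $c : G \times G/\Gamma \to \Gamma$. Define
$$\cQ = (L^\infty(G/\Gamma) \rtimes \Sigma) \ovt M^{\mathrm{op}} \ovt R \ovt M \quad\text{and}\quad w_g = \lambda_g \, \bigl(\overline{u_{c(g,\cdot)}} \ot \Theta(u_{c(g,\cdot)})\bigr) \;\;\text{for}\;\; g \in \Sigma \; .$$
Here $\lambda_g$ are the canonical unitaries of the crossed product and $\overline{u} = (u^*)^{\mathrm{op}}$. Then $w : \Sigma \to \cU(\cQ)$ is a homomorphism, $\cA_i \subset \cQ_i$, and $\Ad w_g$ restricts to $\be_g$ on $\cA_i$.

Assume that $z_k = z_l = 0$ with $k \neq l$. By Lemma \ref{lem.tight}(ii), both $w(\Sigma_k)''$ and $w(\Sigma_l)''$ are $i$-escaping. They commute, so $w(\Sigma_l)''$ is $i$-amenable by Theorem \ref{thm.BDV}(ii). By Theorem \ref{thm.BDV}(i), $w(\Sigma)''$ is $i$-amenable.

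Let $\Gamma$ act on $\cA = R \ovt M \ovt B(L^2(G_i))$ by $\Ad \Phi_i(\Theta(u_\ga))$. By restriction, we get a $\Sigma$-invariant state $\Om$ on $\Ind \cA$ that equals the trace on $\Ind \Phi_i(R \ovt M)$. For $T \in \cA$ and a Borel set $C \subset G$ with disjoint $\Gamma$-translates, let $T_C \in \Ind \cA$ be equal to $T$ on $C$ and to $0$ outside $\Gamma C$. Then $C \mapsto \Om(T_C)$ is given by a bounded density on $G$ that is right $\Sigma$-invariant. This density is thus a constant $\Om_0(T)$.

Since $(\ga \cdot T)_{\ga C} = T_C$, the state $\Om_0$ is $\Gamma$-invariant. Also $\Om_0 \circ \Phi_i = \tau$. So $\Theta(M)$ is $i$-amenable, contradicting (i).

{\bf Step 2.} Let $\cB_i \subset \cA_i$ be the fixed point algebra of $\be(G_{\hat{j}})$, where $j = j(i)$. By \eqref{eq.ergodic}, both $\al(G_i)$ and $\be(G_j)$ act ergodically on $\cB_i$. For the projection $f$ of step~1, the integral $\int_{G_i} \al_g(f) \, dg$ is a scalar, which is finite because $f$ has finite trace.

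By Proposition \ref{prop.torsor}, there is an isomorphism $\iota_i : L^\infty(G_i) \to \cB_i$ under which $\al$ becomes right translation. Then $\be$ acts by left translation, through a continuous homomorphism $\theta_i : G_{j(i)} \to G_i$ with dense image.

{\bf Step 3.} We prove that $j$ is a bijection and that the algebras $\cB_i$ commute.

Take $F_i \in C_c(G_i)$. Using \eqref{eq.trace} and integrating over one factor at a time, we find that the product of the elements $\iota_i(F_i)$, in any order, has $L^2$-norm $\prod_i \|F_i\|_2$. If $k$ is not in the image of $j$, these products are fixed by $\be(G_k)$. This is impossible in a multiple of the regular representation. So $j$ is a bijection.

Fix $i$ and put $y = \prod_{k \neq i} \iota_k(F_k)$. This element is fixed by $\be(G_{j(i)}) \times \al(G_i)$. The commuting left and right actions of $\cB_i$ on $L^2(\Mtil)$ define a positive measure $m$ on $G_i \times G_i$ with
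$$m(C \times D) = \|\iota_i(1_C) \, y \, \iota_i(1_D)\|_2^2 \; .$$
Its first marginal is a finite multiple of the Haar measure, and $m$ is invariant under the diagonal left and right translations. In the coordinates $(g, g' g^{-1})$, the measure $m$ is thus the product of the Haar measure and a finite conjugation invariant measure on $G_i$. By Lemma \ref{lem.groups}(iii), $m$ is concentrated on the diagonal. So $y$ commutes with $\cB_i$. Letting all but one of the $F_k$ increase to $1$, step~3 follows.

{\bf Step 4.} The $\iota_i$ combine into a nondegenerate $*$-homomorphism $\iota : C_0(G) \to \Mtil$, and the $\theta_i$ combine into a continuous injective homomorphism $\theta : G \to G$ with dense image. We have
$$\be_s \al_t(\iota(F)) = \iota((s,t) \cdot F) \; , \quad\text{where}\quad ((s,t) \cdot F)(g) = F(\theta(s)^{-1} g t) \; .$$
Since $\iota(C_c(G)) \subset L^2(\Mtil)$ and the coefficients of $\be$ vanish at infinity, $\theta$ is proper. So $\theta$ is an automorphism, and $\theta = \Ad g_0$ for some $g_0 \in \Gtil$.

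Each $\iota(F)$ is norm continuous under translation, hence a continuous function $G \times G \to \cM$. Put $E_0(F) = \iota(F)(e,e)$. Then $\iota(F)(s,t) = E_0((s,t) \cdot F)$. So $E_0 : C_0(G) \to \cM$ is a nondegenerate $(\Gamma \times \Gamma)$-equivariant $*$-homomorphism. The projection valued measure $E(C) = E_0(g_0 C \cap G)$ shows that $\Theta$ is taut.
\end{proof}

\subsection{Calculus of taut embeddings}

Fix a Borel set $D \subset \Gtil$ of representatives for $\Gtil/\Gamma$, with $e \in D$. Write
$$\Theta(u_\ga) = \sum_{\ga' \in \Gamma} r(\ga,\ga') \ot u_{\ga'} \; .$$
Let $F$ be a projection valued measure on $\Gtil$ with values in $R$ and $F(\Gtil) = 1$. A direct computation shows that $E(C) = \sum_{a \in \Gamma} F(C a^{-1}) \ot p_a$ witnesses the tautness of $\Theta$ if and only if
\begin{equation}\label{eq.normal-form}
r(\ga,\ga') \, F(C) = F(\ga C {\ga'}^{-1}) \, r(\ga,\ga') \quad\text{for all $\ga,\ga' \in \Gamma$ and all Borel sets $C$.}
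\end{equation}
If this holds and $F(D) = 1$, we say that $\Theta$ is in \emph{normal form}.

\begin{lemma}\label{lem.calculus}
Let $\Theta$ be taut and $\nu = \nu_\Theta$.
\begin{enumerate}
\item The projection valued measure $E$ is unique. So $\nu$ is invariant under unitary conjugacy of $\Theta$.
\item There is a unitary $W \in R \ovt M$ such that $\Ad W \circ \Theta$ is in normal form.
\item The embedding $(\id \ot \Theta)\Theta : M \to (R \ovt R) \ovt M$ is taut, with measure $\int_{\Gtil/\Gamma} g\nu \; d\nu(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $E'$ be another such measure. The left and right actions on $L^2(\cM)$ define a measure $m$ on $\Gtil \times \Gtil$ with $m(C \times C') = \|E(C) E'(C')\|_2^2$. It is invariant under the diagonal left and right actions of $\Gamma$. Since $\sum_\ga \rho_\ga E(D) \rho_\ga^* = 1$, we have $m(D \times \Gtil) = \Tr(E(D)) = 1$.

So $m$ descends to a probability measure on $(\Gtil \times \Gtil)/\Gamma$. Its image under $(g,g') \mapsto g' g^{-1}$ is invariant under conjugation by $\Gamma$. By Lemma \ref{lem.groups}(iii), $m$ is concentrated on the diagonal. This means that $E = E'$.

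(ii) The projections $E(D)$ and $1 \ot p_e$ both have center valued trace $1$. Take a partial isometry $v \in \cM$ from the first to the second, and put $W = \sum_\ga \rho_\ga v \rho_\ga^*$.

(iii) Conjugating $\Theta$ by a unitary also conjugates $(\id \ot \Theta)\Theta$ by a unitary. So we may assume that $\Theta$ is in normal form. The coefficients of $(\id \ot \Theta)\Theta$ are $\sum_{\ga'} r(\ga,\ga') \ot r(\ga',\ga'')$. They satisfy \eqref{eq.normal-form} for the image $F_2$ of $F \ot F$ under the multiplication map $\Gtil \times \Gtil \to \Gtil$. The image of $\tau \circ F_2$ in $\Gtil/\Gamma$ is the stated measure.
\end{proof}

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

\subsection{The comultiplication is taut}

Let $P \subset M$ be an irreducible regular subfactor. The group $\Lambda = \cN_M(P)/\cU(P)$ is countable. Choosing representatives $v_h$, the space $L^2(M)$ is the orthogonal direct sum of the subspaces $L^2(P)v_h$, $h \in \Lambda$. Denote by $e_h$ the projection onto $L^2(P) v_h$.

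Given a tracial von Neumann algebra $R$ and a homomorphism $\si : \Lambda \to \cU(R)$, put $V = \sum_h \si(h) \ot e_h$ and $\Theta_\si(x) = V(1 \ot x)V^*$. Then
$$\Theta_\si : M \to R \ovt M : \Theta_\si(a v_h) = \si(h) \ot a v_h \quad\text{for all}\;\; a \in P , \; h \in \Lambda \; .$$

\begin{lemma}\label{lem.comult}
For $R = L(\Lambda)$ and the regular representation $\lambda$, the embedding $\Theta_\lambda$ is taut.
\end{lemma}
\begin{proof}
First let $\si(\Lambda)$ generate a finite factor $R$. We check the hypotheses of Theorem \ref{thm.taut} for $\Theta_\si$. Hypothesis (i) holds by Proposition \ref{prop.regular}, because $1 \ot P \subset \Theta_\si(M)$.

Since $P$ is irreducible, $\Theta_\si(M)' \cap R \ovt M = (\si(\Lambda)' \cap R) \ot 1 = \C 1$. So by the Howe--Moore theorem, the $k$-continuous vectors in $L^2(R \ovt M) \ominus \C 1$ form a representation $\pi$ with coefficients in $C_0(G_k)$. View $L^2(R \ovt M)$ as an $M$-$M$-bimodule through $\Theta_\si$. It contains $H_\pi$ by Lemma \ref{lem.continuous}(ii), and it is generated by the $P$-central vectors $R \ot 1$. By Proposition \ref{prop.regular} and Lemma \ref{lem.mixing}, $\pi = 0$.

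Let $\mathsf{J}$ be the modular conjugation of $M$. Conjugation by $V^*$ maps $\Theta_\si(M)' \cap \cM$ onto $R \ovt \mathsf{J} M \mathsf{J}$, and it maps $1 \ot \mathsf{J} a v_h \mathsf{J}$ to $\si(h) \ot \mathsf{J} a v_h \mathsf{J}$. So the second half of hypothesis (ii) is the first half for the subfactor $\mathsf{J} P \mathsf{J}$ of $\mathsf{J} M \mathsf{J} = L_{\overline{\mu}}(\Gamma)$. Hence $\Theta_\si$ is taut.

Now disintegrate $L(\Lambda)$ over its center. Almost every fiber of $\Theta_\lambda$ is of the form just treated. Tautness is expressed by countably many Borel conditions on a representation of $C_0(\Gtil)$. By Lemma \ref{lem.calculus}(i), they have a unique solution in each fiber. These solutions thus form a measurable field, and we take their direct integral.
\end{proof}

\subsection{Irreducible regular subfactors have finite index}

\begin{proposition}\label{prop.finite}
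The group $\Lambda$ is finite.
\end{proposition}
\begin{proof}
Write $R = L(\Lambda)$, $\Theta = \Theta_\lambda$ and $\nu = \nu_\Theta$. Let $\Delta : R \to R \ovt R$ be the comultiplication. We use two $M$-$M$-bimodule structures on $L^2(R \ovt M)$. In both, the left action is through $\Theta$. The right action is through $\Theta$ for $\cK_1$ and through $1 \ot M$ for $\cK_2$. Both bimodules are generated by the $P$-central vectors $R \ot 1$, and $P$ is diffuse. By Lemma \ref{lem.mixing} for $J = \{1,\ldots,n\}$,
\begin{equation}\label{eq.no-mixing}
\text{neither $\cK_1$ nor $\cK_2$ contains $H_\pi$ for a nonzero $\pi$ with coefficients in $c_0(\Gamma)$.}
\end{equation}

{\bf Step 1.} Let $H < \Gtil$ be the stabilizer of $\nu$. We prove that $\nu(H/\Gamma) = 1$.

Since $(\id \ot \Theta)\Theta = (\Delta \ot \id)\Theta$ and $\Delta$ preserves the trace, Lemma \ref{lem.calculus} gives $\nu = \int g \nu \, d\nu(g)$. We now argue as for idempotent measures on compact groups. Take a real $f \in C_c(\Gtil/\Gamma)$ and define $\varphi(g) = \int f \, d(g\nu)$, which is a bounded function on $\Gtil/\Gamma$. Lifting $\nu$ to $D$, we have
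$$\int \varphi(g g') \, d\nu(g') = \varphi(g) \quad\text{and}\quad \iint \varphi(gg')^2 \, d\nu(g') \, d\nu(g) = \int \varphi^2 \, d\nu \; .$$
Hence $\iint |\varphi(gg') - \varphi(g)|^2 \, d\nu(g') \, d\nu(g) = 0$. Letting $f$ run through a countable dense set, we find that $g g' \nu = g \nu$ for a.e.\ $(g,g')$. So $g' \in H$ for a.e.\ $g'$.

{\bf Step 2.} We prove that $\nu$ has an atom at the coset $\Gamma$.

By step~1 and Lemma \ref{lem.groups}(iv), it suffices to rule out that $G \subset H$. In that case, $\nu$ is the invariant measure on $H/\Gamma$. By Lemma \ref{lem.groups}(i), the centralizer in $H$ of any $\ga \in \Gamma \setminus \{e\}$ has measure zero. So $\Gamma$ acts essentially freely on $H/\Gamma$.

The measure $E$ embeds $L^\infty(H/\Gamma)$ equivariantly into $R \ovt M$. By freeness, the image is orthogonal to $\Theta(u_\ga)$ for all $\ga \neq e$. Hence $\cK_1$ contains $H_\pi$, where $\pi$ is the orthogonal complement of the $G$-invariant vectors in $L^2(H/\Gamma)$. This representation is nonzero. Since $\Gamma$ is irreducible, it has no nonzero $G_k$-invariant vectors. By the Howe--Moore theorem, we contradict \eqref{eq.no-mixing}.

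{\bf Step 3.} Let $\Theta' = \Ad W \circ \Theta$ be in normal form, with measures $E'$ and $F$. By step~2, $q = F(\{e\})$ is nonzero. The projection $q \ot 1 = E'(\Gamma)$ commutes with $\Theta'(M)$, and this relative commutant equals $\cZ(R) \ot 1$. So $q \in \cZ(R)$. By \eqref{eq.normal-form}, $r(\ga,\ga')q = 0$ for $\ga \neq \ga'$. Therefore
\begin{equation}\label{eq.pi}
\Theta'(u_\ga)(q \ot 1) = \pi(\ga) \ot u_\ga \; ,
\end{equation}
where $\pi : \Gamma \to \cU(Rq)$ is a homomorphism. We prove that every nonzero weak limit point $T$ of $\pi(\Gamma)$ is a unitary of $Rq$.

Take a unitary $\Om \in R \ovt R \ovt M$ that conjugates $(\id \ot \Theta')\Theta'$ to $(\Delta \ot \id)\Theta'$. By Lemma \ref{lem.calculus}(i), it conjugates their projection valued measures. The value of the first at $\{e\}$ dominates $q \ot q \ot p_e$, by the proof of Lemma \ref{lem.calculus}(iii). The value of the second is $\Delta(q) \ot p_e$. So $\Om(q \ot q \ot 1) = \Om_0 \ot 1$ for a unitary $\Om_0 \in Rq \ovt Rq$, and
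$$q \ot q \leq \Delta(q) \; , \qquad \Delta(\pi(\ga)) \, \Om_0 = \Om_0 \, (\pi(\ga) \ot \pi(\ga)) \; .$$
Consider the positive functional $\psi(x) = (\tau \ot \tau)(\Delta(x)(q \ot q))$ on $Rq$. For $x \geq 0$, we have $\psi(x) \leq (\tau \ot \tau)(\Delta(x)(1 \ot q)) = \tau(q)\tau(x)$, with equality for $x = q$. So $\psi = \tau(q) \tau$.

Taking weak limits gives $\Delta(T)\Om_0 = \Om_0(T \ot T)$. Hence $\tau(q) \|T\|_2^2 = \|T\|_2^4$. So $\|T\|_2^2 = \tau(q)$ and the contraction $T$ is a unitary.

{\bf Step 4.} Let $K$ be the strong closure of $\pi(\Gamma)$ in $\cU(Rq)$. By step~3, the set
$$\{T \in K \mid |\tau(T)| \geq \tau(q)/2\}$$
is a compact, conjugation invariant neighborhood of the identity. So $K$ is locally compact. This set generates an open normal subgroup $K_0$ that is compactly generated and has precompact conjugacy classes. By \cite[Theorem 3.20]{GM71}, the commutator subgroup of such a group is precompact. Put $N = \pi^{-1}(K_0)$. This is a normal subgroup of $\Gamma$, and $\pi(N)$ is dense in $K_0$.

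If $N = \{e\}$, then $K$ is discrete and $\pi$ is injective. By step~3, $\pi(\ga) \to 0$ weakly as $\ga \to \infty$. By \eqref{eq.pi}, $\cK_2$ contains $H_\pi$, where $\pi$ acts on $L^2(Rq)$. This contradicts \eqref{eq.no-mixing}.

By the normal subgroup theorem, $N$ thus has finite index. Since $\Gamma$ is nonamenable, $[N,N]$ is nontrivial and has finite index as well. So $K$ is compact, and $\pi$ has a nonzero finite dimensional subrepresentation. Then $\cK_2$ has a nonzero subbimodule that is finitely generated as a right $M$-module.

If $\Lambda$ were infinite, the unitaries $\Theta(v_h) = \lambda_h \ot v_h$ would satisfy $\|E_{1 \ot M}(x \Theta(v_h) y)\|_2 \to 0$ as $h \to \infty$, for all $x,y \in R \ovt M$. By \cite[Corollary 2.3]{Pop06}, this excludes such a subbimodule. So $\Lambda$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Let $P \subset M^t$ be regular, with normalizer $\cG$. Since $\cG$ acts ergodically on $\cZ(P)$, the algebra $P$ is finite dimensional or diffuse. Assume that $P$ is diffuse. By Proposition \ref{prop.regular}, $Q = P' \cap M^t$ is finite dimensional.

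Let $z$ be a minimal central projection of $Q$. Then $(P \vee Q)z \subset z M^t z$ is an irreducible subfactor. It is regular, because for $u \in \cG$, the element $z u z$ is either zero or a normalizing unitary. Irreducibility and regularity of subfactors are preserved under amplification. By Proposition \ref{prop.finite}, $(P \vee Q)z \subset z M^t z$ has finite index. This holds for all $z$, so that $P \vee Q$, and hence $P$, has finite index in $M^t$.
\end{proof}

\section{Proof of Theorem \ref{thm.B}}

\begin{lemma}\label{lem.simple}
There is a finitely generated simple lattice $\Gamma \in \cL$ such that $N_{\Gtil}(\Gamma)/\Gamma$ is finite and acts faithfully on the free abelian group $H_2(\Gamma,\Z)$, which has finite rank.
\end{lemma}
\begin{proof}
We use the one-vertex square complexes of \cite{BM00b}. Such a complex has sets $A$ and $B$ of horizontal and vertical loops, and every pair in $A^{\pm} \times B^{\pm}$ is the corner of exactly one square. Its fundamental group acts freely on a product of two trees, and transitively on the vertices. The complex is determined by the involution of $A^\pm \times B^\pm$ that sends a corner to the opposite corner.

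By \cite[Section 6]{BM00b}, there is such a complex, with loops $A_0$ and $B_0$, whose fundamental group is not residually finite and whose local permutation groups are $\Alt(A_0^\pm)$ and $\Alt(B_0^\pm)$. We enlarge it. Take $A = A_0 \sqcup A_1 \sqcup A_2$ and $B = B_0 \sqcup B_1 \sqcup B_2$, with $|A_2| = |B_2| = 2$, $|A| = k$ and $|B| = l = k+1$, where $k$ is large. Add squares expressing that, by conjugation,
\begin{itemize}[topsep=0.5ex,itemsep=0.3ex]
\item each $a \in A_1$ permutes $B_0 \cup B_1$, and each $a \in A_2$ permutes $B_0 \cup B_2$;
\item each $b \in B_1$ permutes $A_0 \cup A_2$, and each $b \in B_2$ permutes $A_0 \cup A_1$.
\end{itemize}
Every corner then occurs exactly once. In each of these four families, we choose two of the permutations so that they generate the full symmetric group. The others are arbitrary. For large $k$, this gives more than $2^{k^2}$ labeled complexes.

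For each of them, the local groups are $\Alt(A^\pm)$ and $\Alt(B^\pm)$. The fundamental group contains the original one, so it is not residually finite and its projections are not discrete. By \cite[Propositions 3.2.1 and 3.3.1]{BM00a}, the closures of the projections are the universal groups $U(\Alt(2k))$ and $U(\Alt(2l))$. Their type preserving subgroups $G_1$ and $G_2$ are simple and transitive on the boundary. So the type preserving subgroup of the fundamental group belongs to $\cL$. By the normal subgroup theorem, its finite residual $\Gamma$ has finite index, belongs to $\cL$ and is simple.

Let $Y$ be the finite square complex $\Gamma \backslash (X_1 \times X_2)$. Then $H_2(\Gamma,\Z) = H_2(Y,\Z)$ is free abelian, $H_1(Y,\Z) = 0$, and $N_{\Gtil}(\Gamma)/\Gamma$ acts faithfully on $Y$. Since $k \neq l$, this action preserves the horizontal and vertical directions.

Assume that a nontrivial $h \in N_{\Gtil}(\Gamma)/\Gamma$ acts trivially on $H_2(Y,\Z)$. Let $c_i$ be the number of $i$-cells of $Y$ and $t_i$ the trace of $h$ on the $i$-chains. The Hopf trace formula gives $t_0 - t_1 + t_2 = c_0 - c_1 + c_2$, so that
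\begin{equation}\label{eq.Hopf}
c_2 - t_2 \leq c_1 - t_1 \; .
\end{equation}
If $h$ preserves the types of the vertices, $c_i - t_i$ is the number of $i$-cells moved by $h$. Every moved edge lies in more than $4$ squares, all of which are moved. This contradicts \eqref{eq.Hopf}.

So $h$ does not preserve the types. A square that is mapped to itself with the same orientation is then rotated by a half turn. By \eqref{eq.Hopf}, this happens for all but at most $2c_1 = 2(k+l)c_0$ squares. So there is a vertex $v$ at which all but at most $8(k+l)$ corners belong to such squares.

Using the labels of the edges at $v$ and $h(v)$, the map $h$ defines permutations $\kappa_A$ of $A^\pm$ and $\kappa_B$ of $B^\pm$. The opposite corner map then agrees with $\kappa_A \times \kappa_B$ outside at most $8(k+l)$ corners. The number of labeled complexes with this property is at most $(2k)! \, (2l)! \, (4kl)^{16(k+l)}$. For large $k$, this is smaller than $2^{k^2}$. So one of our complexes admits no such $h$.
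\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Take $\Gamma$ as in Lemma \ref{lem.simple}. The finite group $N_{\Gtil}(\Gamma)/\Gamma$ acts faithfully on the torus $H^2(\Gamma,\T) = \operatorname{Hom}(H_2(\Gamma,\Z),\T)$. So almost every class has trivial stabilizer. Take $\mu$ in such a class and put $M = L_\mu(\Gamma)$.

{\bf Claim.} If $R$ is finite dimensional, every taut $\Theta : M \to R \ot M$ is unitarily conjugate to $x \mapsto 1 \ot x$.

We may assume that $\Theta$ is in normal form. Then $F$ has finite support. Let $g \in D$ with $q = F(\{g\}) \neq 0$. The $\Gamma$-orbit of $g\Gamma$ is finite, hence a single point because $\Gamma$ is simple. So $\Gamma \subset g \Gamma g^{-1}$, with finite index, and $g$ normalizes $\Gamma$. By \eqref{eq.normal-form},
$$\Theta(u_\ga)(q \ot 1) = \pi(\ga) \ot u_{g^{-1} \ga g}$$
for a projective representation $\pi : \Gamma \to \cU(qRq)$. Finitely generated linear groups are residually finite, so $\pi$ takes scalar values. Thus $g$ fixes the class of $\mu$, and $g = e$. Then $q = 1$ and $\pi$ is a character, hence trivial. This proves the claim.

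Let $P \subset M$ be an irreducible regular subfactor. By Lemma \ref{lem.comult}, Proposition \ref{prop.finite} and the claim, $\Theta_\lambda(x) = W(1 \ot x)W^*$ for a unitary $W \in L(\Lambda) \ot M$. This unitary commutes with $1 \ot P$, so that $W \in L(\Lambda) \ot 1$. Hence $\Lambda = \{e\}$ and $P = M$.

Next, every automorphism of $M$ satisfies the hypotheses of Theorem \ref{thm.taut} with $R = \C$. Indeed, $M$ is not $k$-amenable, and by Lemma \ref{lem.continuous}(ii), a $k$-continuous vector in $L^2(M)$ is orthogonal to all $u_\ga$ with $\ga \neq e$. By the claim, all automorphisms of $M$ are inner. Both conclusions pass to the amplifications of $M$.

Finally, let $P \subset M^t$ be diffuse and regular, and put $Q = P' \cap M^t$. As in the proof of Theorem \ref{thm.A}, $Q$ is finite dimensional and now $(P \vee Q)z = z M^t z$ for every minimal central projection $z \in Q$. So $Pf = f M^t f$ for every minimal projection $f \in Q$. All these $f$ have the same trace, because the normalizer of $P$ acts ergodically on $Q$.

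Suppose that two minimal projections $f,f' \in Q$ lie under the same minimal central projection of $P$. Then $xf \mapsto xf'$ is an isomorphism $f M^t f \to f' M^t f'$. By the previous paragraphs, it is implemented by a partial isometry in $M^t$, and this partial isometry belongs to $Q$. So $\cZ(P) = \cZ(Q)$, and we conclude that $P = \bigoplus_z Pz = Q' \cap M^t$.
\end{proof}

\end{document}
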